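\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\N{{\mathbb N}}
\def\E{{\mathbb E}}
\def\LL{\mathcal L}
\def\EE{\mathcal E}
\def\NN{\mathcal N}
\def\eps{\varepsilon}
\def\vp{\varphi}
\def\bg{\mathbf g}
\def\bw{\mathbf w}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Id}{Id}
\newcommand{\wick}[1]{{:}#1{:}}

\begin{document}

\title[Log-Sobolev inequality for $P(\vp)_2$]{Lyapunov functions and the logarithmic Sobolev inequality for the $P(\vp)_2$ models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the weakly coupled $P(\vp)_2$ measures satisfy a logarithmic Sobolev inequality, uniformly in the lattice spacing, the volume and the external field. For a scalar field, $P$ is any polynomial bounded from below. Fields with several components, such as the $O(n)$ models, are also covered. On a torus of fixed size the inequality holds at every coupling. Large fields are controlled by Lyapunov functions, and neither correlation inequalities nor cluster expansions are used.
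\end{abstract}

\maketitle

\section{\bf Introduction.}

Hypercontractivity and the logarithmic Sobolev inequality grew out of the construction of quantum fields in two dimensions \cite{Ne,Gr}, where they were applied to the free field. Much less is known about the interacting fields. The purpose of this paper is to prove the inequality for polynomial interactions of arbitrary degree, with a constant that survives both the continuum limit and the infinite volume limit. We first describe the measures.

Let $\Lambda=(\eps\Z/L\Z)^2$, where $0<\eps\le1\le L$ and $L/\eps$ is an integer. We write $|x|$ for the distance from $x\in\Lambda$ to $0$ induced by the maximum norm, and $\int f\,dx=\eps^2\sum_{x\in\Lambda}f(x)$. Kernels and convolutions refer to this measure. A field is a map $\vp:\Lambda\to\R^n$. The scalar product of fields is $(\vp,\vp')=\int\vp_x\cdot\vp'_x\,dx$, and $\|\cdot\|$ and $\nabla$ are the associated norm and gradient. Let $\Delta f(x)=\eps^{-2}\sum_e(f(x+\eps e)-f(x))$, the sum being over the four unit vectors of $\Z^2$, and let $G_t(x-y)$ be the kernel of $G_t=(-\Delta+t)^{-1}$.

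The Wick ordering of a polynomial $Q(z)$ on $\R^n$ is $\wick Q=\exp(-\frac12G_1(0)\Delta_z)Q$. Given a polynomial $P$, a coupling constant $\lambda\in(0,1]$, a squared mass $t\ge1$ and an external field $h:\Lambda\to\R^n$, we put $U=\wick P$ and
\begin{equation}\label{measure}
\mu_{t,h}(d\vp)\ \propto\ \exp\Big(-\frac12(\vp,(-\Delta+t)\vp)-\lambda\int U(\vp_x)\,dx+(h,\vp)\Big)\,d\vp .
\end{equation}
Other values of $\lambda>0$ and $t\in\R$ can be absorbed into $P$. In Sections \ref{secgene} and \ref{seccov} we assume
\begin{itemize}
\item[{\bf (H)}] $P$ has degree $p\ge4$, and its homogeneous part $P_0$ of degree $p$ satisfies $\Hess P_0(z)\ge c_0|z|^{p-2}\Id$ for some $c_0>0$.
\end{itemize}
For $n=1$ this covers every polynomial that is bounded from below and is not of degree at most two. For $n\ge2$ it covers $|z|^p$, with $p$ even, plus arbitrary terms of lower degree.

The logarithmic Sobolev constant $C_{LS}(\mu)$ is the best constant in
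\begin{equation}\label{LSI}
\Ent_\mu(f^2):=\mu(f^2\log f^2)-\mu(f^2)\log\mu(f^2)\le C_{LS}\,\mu(\|\nabla f\|^2),
\end{equation}
for $f$ bounded and Lipschitz. This inequality (LSI for short) is equivalent to the exponential decay of entropy, and to hypercontractivity, for the stochastic quantization dynamics of $\mu$; see \cite{BGL}. The problem is to bound $C_{LS}$ independently of $\eps$ and $L$. Since $G_1(0)$ diverges like $\log(1/\eps)$, the Hessian of $U$ has no lower bound uniform in $\eps$. The Bakry--\'Emery criterion and the theory of unbounded lattice spins \cite{Ze,Yo,BH} therefore give no such bound.

Bauerschmidt and Bodineau \cite{BB} introduced a multiscale criterion and solved the corresponding problem for the sine-Gordon model with $\beta<6\pi$. The sinh-Gordon model was treated recently in \cite{ABBD}. The work closest to ours is that of Bauerschmidt and Dagallier \cite{BD}. They prove a uniform LSI for the scalar $\vp^4$ model, in dimensions two and three, whenever the susceptibility is bounded. The criterion requires a covariance estimate for \emph{every} external field, however large and irregular. In \cite{BD} this is reduced to $h=0$ by the correlation inequality of Ding, Song and Sun \cite{DSS} for Ising models, a reduction which is not available under (H). To our knowledge, the uniform LSI has remained open for general $P$, and for $n\ge2$, even at weak coupling. We prove it here.

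To deal with large fields on a fixed torus we use the idea of Cattiaux, Guillin, Wang and Wu \cite{CGWW}. One compares with a simpler reference object, and a Lyapunov function pays for the unbounded error. For a $\mu$-symmetric diffusion operator $\LL$ with Dirichlet form $\EE$, their tool is the inequality
\begin{equation}\label{lyap}
\int f^2\,\frac{-\LL W}{W}\,d\mu\le\EE(f,f),\qquad W>0,
\end{equation}
which follows by integrating by parts and completing a square. We apply \eqref{lyap} directly on the space of fields. To get constants independent of $L$, we use instead a Lyapunov function on $\Lambda$, for a random walk killed where the mean of the field is large. A large mean reduces the fluctuations nearby, so that Wick ordering subtracts too much. The Lyapunov function shows that the killing always outweighs this error.

The main theorem is stated in Section \ref{secgene} and reduced there to a covariance estimate, which is proved in Section \ref{seccov}. Besides the Lyapunov function, that proof uses Eldan's stochastic localization \cite{El}, and a continuity argument for the Schwinger--Dyson equation in the spirit of Brydges, Fr\"ohlich and Sokal \cite{BFS}. Section \ref{secfixed} treats arbitrary coupling on a fixed torus.

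In Sections \ref{secgene} and \ref{seccov}, constants $C$ depend only on $P$ (hence on $n$ and $p$) and on their subscripts. Constants $B$ may also depend on $\eps$, $L$ and $\lambda$, but never on $t$ or $h$.

\section{\bf A general result.}\label{secgene}

\subsection{Weak coupling case.}

Put $q=p-1$ and
\begin{equation}\label{omega}
m_t=\min(\sqrt t,\,1/\eps),\qquad \rho(r)=\frac{e^{-r/(8q)}}{(1+r)^{3}},\qquad \omega_t(x)=\frac{m_t^2}{t}\,\rho(m_t|x|).
\end{equation}
Note that $\omega_t\le1$. Since $m_t\eps\le1$, we have $\int(1+m_t|x|)^{-3}dx\le Cm_t^{-2}$, so $\int\omega_t\,dx\le C/t$. For a matrix, $|\cdot|$ denotes the operator norm.

\begin{theorem}\label{thmmain}
Assume {\rm(H)}. There exist $\eta_0\in(0,1]$ and $C$, depending only on $P$, such that the following holds if $0<\lambda\le1\le t$ and $\lambda/t\le\eta_0$. For all $\eps$, $L$ and $h$,
\begin{equation}\label{mainlsi}
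C_{LS}(\mu_{t,h})\le\frac2t\Big(1+C(\lambda/t)^{1/q}\Big),
\end{equation}
and for all $x,y\in\Lambda$,
\begin{equation}\label{maincov}
|\Cov_{\mu_{t,h}}(\vp_x,\vp_y)|\le G_t(x-y)+C(\lambda/t)^{1/q}\,\omega_t(x-y).
\end{equation}
\end{theorem}

We recall the facts on stochastic localization that we need \cite{El,CE,BBD}. Let $\vp$ have law $\mu_{t,h}$, and let $X$ be an independent standard Brownian motion in the Euclidean space of fields. For $s\ge t$ put $h_s=h+(s-t)\vp+X_{s-t}$. The conditional law of $\vp$ given $(h_r)_{t\le r\le s}$ is $\mu_s:=\mu_{s,h_s}$. If $F$ and $F'$ have at most polynomial growth, then $\mu_s(F)$ is a continuous martingale which converges in $L^2$ to $F(\vp)$, and
\begin{equation}\label{bracket}
\frac{d}{ds}\big\langle\mu_\cdot(F),\mu_\cdot(F')\big\rangle_s=\int\Cov_{\mu_s}(F,\vp_z)\cdot\Cov_{\mu_s}(F',\vp_z)\,dz .
\end{equation}
We write $\E$ for the expectation over this process.

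Let $\chi_s$ be the supremum over $h$ of the norm of the covariance operator of $\mu_{s,h}$. The next lemma is a form of the criteria of \cite{BB,CE}. We include its proof to fix the normalization.

\begin{lemma}\label{lemcrit}
For all $t\ge1$ and all $h$,
$$C_{LS}(\mu_{t,h})\le\frac2t\exp\int_t^\infty\Big(\chi_s-\frac1s\Big)_+ds .$$
\end{lemma}

\begin{proof}
We may assume that $F=f^2$ is bounded away from $0$. The Hessian of the log-Laplace transform of $\mu_s$ is everywhere at most $\chi_s$. So for every field $k$ the entropy inequality gives
$$(k,\Cov_{\mu_s}(F,\vp))\le\Ent_{\mu_s}(F)+\tfrac12\chi_s\|k\|^2\mu_s(F).$$
Optimizing in $k$, we get $\|\Cov_{\mu_s}(F,\vp)\|^2\le2\chi_s\,\mu_s(F)\Ent_{\mu_s}(F)$. By It\^o's formula and \eqref{bracket},
$$\frac d{ds}\E\Ent_{\mu_s}(F)=-\frac12\,\E\,\frac{\|\Cov_{\mu_s}(F,\vp)\|^2}{\mu_s(F)}\ge-\chi_s\,\E\Ent_{\mu_s}(F).$$
By (H), $\lambda\Hess U\ge-B$. For large $T$ the Bakry--\'Emery criterion thus applies to $\mu_T$, and
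$$\Ent_{\mu_{t,h}}(f^2)\le\exp\Big(\int_t^T\chi_s\,ds\Big)\,\frac2{T-B}\,\mu_{t,h}(\|\nabla f\|^2).$$
Let $T\to\infty$.
\end{proof}

\begin{proof}[Proof of \eqref{mainlsi}, given \eqref{maincov}]
For $s\ge t$ we have $\lambda/s\le\eta_0$. Since $\int G_s\,dx=1/s$, Schur's test and \eqref{maincov} give
\begin{equation}\label{chi}
\chi_s\le\frac1s\Big(1+C(\lambda/s)^{1/q}\Big).
\end{equation}
Now apply Lemma \ref{lemcrit}.
\end{proof}

\begin{remark}
(1) The theorem covers both unit mass with small $\lambda$, and $\lambda=1$ with large mass. The leading term $2/t$ is the constant of the free field. Some smallness is necessary for a bound independent of $L$, because these models have phase transitions \cite{GJS2}.

(2) Suppose that $\eps\to0$ and $L\to\infty$ along a sequence for which the variables $(\vp,k)$, $k\in C_c^\infty(\R^2,\R^n)$, converge jointly in law. Take $f=F((\vp,k_1),\dots,(\vp,k_j))$ with $F\in C_b^\infty$. Both sides of \eqref{LSI} converge, so the limiting field on $\R^2$ satisfies the LSI for such functions, with the constant \eqref{mainlsi}.

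(3) For $h=0$, exponential decay of correlations at weak coupling goes back to the cluster expansion of Glimm, Jaffe and Spencer \cite{GJS}. The point of \eqref{maincov} is that it is uniform in $h$. For a pathwise approach to ergodicity in infinite volume, see \cite{DHYZ}. \hfill$\diamondsuit$
\end{remark}

\subsection{General case.}

Without the smallness assumption, the LSI is reduced to a covariance bound.

\begin{theorem}\label{thmgene}
Assume {\rm(H)}, let $0<\lambda\le1\le t$, and put $\bar\chi=\sup_{s\ge t}\chi_s$. Then, with $C$ depending only on $P$,
$$2\bar\chi\le\sup_{s\ge t}\,\sup_h\,C_{LS}(\mu_{s,h})\le Ce^{C\bar\chi}.$$
\end{theorem}

\begin{proof}
The LSI implies the Poincar\'e inequality with constant $C_{LS}/2$. Applied to linear functions, this gives the lower bound. For the upper bound use Lemma \ref{lemcrit}, with \eqref{chi} when $s\ge1/\eta_0$ and with $\chi_s\le\bar\chi$ otherwise.
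\end{proof}

For the scalar $\vp^4$ model, \cite{BD} gives more, since only the susceptibility in zero field is needed there. We do not obtain such a reduction for general $P$.

\section{\bf Covariance estimates in an arbitrary external field.}\label{seccov}

This section proves \eqref{maincov}. We begin with estimates for the free field and then build the Lyapunov function. The last two subsections use it to compare $\mu_{t,h}$ with a Gaussian field whose mass depends on the position.

\subsection{Estimates for the free field.}

\begin{lemma}\label{lemgreen}
Let $s\ge t\ge1$, $k\ge1$ and $\Theta_t=G_t+\omega_t$. Then
\begin{enumerate}
\item[(a)] $\int G_t(x)^k\,e^{m_t|x|/2}\,dx\le C_k\,m_t^{2k-2}\,t^{-k}\le C_k/t$,
\item[(b)] $0\le G_1(0)-G_t(0)\le C(1+\log t)$,
\item[(c)] $\Theta_t*\Theta_t\le C\,\omega_t/t$,
\item[(d)] $G_t*\omega_s^q\le C\,(st)^{-1/2}\,\omega_t^q$.
\end{enumerate}
\end{lemma}

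\begin{proof}
Let $\pi_\tau$ be the kernel of $e^{\tau\Delta}$, so that $G_t=\int_0^\infty e^{-t\tau}\pi_\tau\,d\tau$. Since $L\ge1$, the Fourier series of $\pi_\tau$ gives $\pi_\tau\le C\min(\eps^{-2},1+1/\tau)$. This yields (b).

Each coordinate of the corresponding walk on $\eps\Z^2$ has Laplace transform $\exp(2\tau\eps^{-2}(\cosh a\eps-1))$, which is at most $e^{2a^2\tau}$ when $|a|\eps\le1$. Hence $\int\pi_\tau e^{m_t|x|/2}dx\le4e^{t\tau/2}$. By Minkowski's inequality, the $k$-th root of the integral in (a) is at most
$$C\int_0^\infty e^{-t\tau/2}\min(\eps^{-2},1+1/\tau)^{1-1/k}\,d\tau\le C_k\,t^{-1}m_t^{2-2/k}.$$
This proves (a).

Write $\rho_t(x)=\rho(m_t|x|)$ and $\tilde G=G_t\,\rho_t^{-q}$. By (a), $\|\tilde G\|_{L^1}\le C/t$ and $\|\tilde G\|_{L^2}\le Cm_t/t$. The triangle inequality gives
\begin{equation}\label{supermult}
\rho_t(z)\rho_t(x-z)\le\rho_t(x).
\end{equation}
Therefore $G_t*G_t\le\|\tilde G\|_{L^2}^2\,\rho_t$ and $G_t*\omega_t\le\|\tilde G\|_{L^1}\,\omega_t$, and both are at most $C\omega_t/t$. One of $|z|$ and $|x-z|$ is at least $|x|/2$, so we also have
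$$\rho_t(z)\rho_t(x-z)\le8\rho_t(x)\Big((1+m_t|z|)^{-3}+(1+m_t|x-z|)^{-3}\Big).$$
This gives $\omega_t*\omega_t\le C\omega_t/t$, and (c) follows.

Finally, $m_s\ge m_t$ and \eqref{supermult} imply
$$\rho_s(z)^q\le\rho_t(z)^q\Big(\frac{1+m_t|z|}{1+m_s|z|}\Big)^2\le\frac{2\rho_t(x)^q}{\rho_t(x-z)^q}\Big(\frac{m_t}{m_s}+\frac1{(1+m_s|z|)^2}\Big).$$
Integrate against $G_t(x-z)\,dz$, using the $L^1$ bound on $\tilde G$ for the first term and the $L^2$ bound for the second. We obtain
$$G_t*\omega_s^q\le C\Big(\frac{m_s^2}s\Big)^q\frac{m_t}{t\,m_s}\,\rho_t^q .$$
Since $m_s^2/s$ is non-increasing, $(m_s^2/s)^q\le(m_t^2/t)^{q-1/2}\,m_s/\sqrt s$. This proves (d).
\end{proof}

\subsection{A Lyapunov function for the killed walk.}

Let $w:\Lambda\to[0,\infty)$ be arbitrary, and let $g_t=(-\Delta+t+w)^{-1}$. By the maximum principle, $0\le g_t(x,y)\le G_t(x-y)$. The loss of variance caused by $w$ is
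$$\delta(x)=G_t(0)-g_t(x,x)\ge0 .$$
It can be as large as $\log(1/\eps)$. Nevertheless, every power of $\delta$ is allowed in a Lyapunov condition for $\Delta-t-w$, with a bounded Lyapunov function.

\begin{lemma}\label{lemlyap}
Let $t\ge1$ and $k\ge2$. There is a function $W$ on $\Lambda$ such that
$$1\le W\le C_k,\qquad(\Delta-t-w)W=-(t+w+t\,\delta^k),$$
where $C_k$ depends only on $k$. In particular, for all $x$,
\begin{equation}\label{potential}
\int g_t(x,z)\,\big(t+w(z)+t\,\delta(z)^k\big)\,dz\le C_k .
\end{equation}
\end{lemma}

\begin{proof}
The solution of the equation is the left side of \eqref{potential}, that is, $W=1+t\,g_t(\delta^k)$. We have to bound it from above.

For $s\ge t$ put $\kappa_s=g_sw=1-s\,g_s1$, which takes values in $[0,1]$. Then
$$\int\big(G_s(x-y)-g_s(x,y)\big)\,dy=\kappa_s(x)/s .$$
As operators, $g_t=\int_t^\infty g_s^2\,ds$, and the same holds for $G_t$. For numbers $0\le g\le G$ we have $G^2-g^2\le2G^{3/2}(G-g)^{1/2}$. The Cauchy--Schwarz inequality and Lemma \ref{lemgreen}(a) then give
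$$\delta(x)=\int_t^\infty\!\!\int\big(G_s(x-y)^2-g_s(x,y)^2\big)\,dy\,ds\le C\int_t^\infty\kappa_s(x)^{1/2}\,\frac{ds}s .$$
Apply H\"older's inequality with the weight $(s/t)^{1/(2k)}$, and use $\kappa_s^{k/2}\le\kappa_s$:
$$\delta^k\le C_k\int_t^\infty\kappa_s\,\Big(\frac st\Big)^{1/2}\frac{ds}s .$$
Resolvents commute, so $g_t\kappa_s=g_s\kappa_t\le g_s1\le1/s$. Hence
$$g_t(\delta^k)\le C_k\int_t^\infty\Big(\frac st\Big)^{1/2}\frac{ds}{s^2}=\frac{2C_k}t .$$
\end{proof}

For $n\ge2$ the mass will be a matrix. The next lemma compares it with the scalar case.

\begin{lemma}\label{lemmatrix}
Let $\bw(x)$ be symmetric matrices with $w\Id\le\bw\le C_0\,w\Id$, where $C_0\ge1$, and let $\bg_t=(-\Delta+t+\bw)^{-1}$. Then
$$|\bg_t(x,y)|\le g_t(x,y),\qquad|G_t(0)\Id-\bg_t(x,x)|\le C_0\,\delta(x).$$
\end{lemma}

\begin{proof}
If $u=\bg_tf$, then $(-\Delta+t+w)|u|\le|f|$. This is clear where $u_x=0$. Elsewhere it follows by taking the scalar product of the equation with $u_x/|u_x|$. Thus $|u|\le g_t|f|$, which is the first bound.

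The inverse is decreasing and convex on positive definite matrices. So, as quadratic forms,
$$0\le G_t-\bg_t\le G_t-(-\Delta+t+C_0w)^{-1}\le C_0(G_t-g_t).$$
The second bound follows by restriction to the site $x$.
\end{proof}

\subsection{The Schwinger--Dyson equation.}

Fix $\mu=\mu_{t,h}$, and let $\psi=\mu(\vp)$ and $\xi=\vp-\psi$. From now on we choose
$$w(x)=c_0\lambda|\psi_x|^{p-2},\qquad\bw(x)=\lambda\Hess P_0(\psi_x).$$
By (H), Lemma \ref{lemmatrix} applies with $C_0$ depending only on $P$.

We shall use the Wick powers relative to $\mu$ itself, that is, the Appell polynomials (see e.g.\ \cite{AT}). They are the polynomials $A_\alpha(x)$ in $\vp_x$ defined by
$$\frac{e^{\zeta\cdot\xi_x}}{\mu(e^{\zeta\cdot\xi_x})}=\sum_{\alpha\in\N^n}A_\alpha(x)\,\zeta^\alpha .$$
Thus $A_0=1$, the $A_\alpha(x)$ with $|\alpha|=1$ are the components of $\xi_x$, and $\mu(A_\alpha(x))=0$ for $\alpha\ne0$. Moreover $\partial^\beta A_\alpha=A_{\alpha-\beta}$ if $\beta\le\alpha$, and $\partial^\beta A_\alpha=0$ otherwise. Every polynomial $Q$ satisfies
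\begin{equation}\label{appell}
Q(\vp_x)=\sum_\alpha\mu\big(\partial^\alpha Q(\vp_x)\big)\,A_\alpha(x),
\end{equation}
since this is true for the $A_\alpha$, which form a basis.

Below, $\alpha$ and $\beta$ satisfy $1\le|\alpha|,|\beta|\le q$. Put $e_\beta=\beta\in\R^n$ if $|\beta|=1$, and $e_\beta=0$ otherwise. With $U'$ denoting the gradient of $U$ on $\R^n$, define
$$u_\beta(x,y)=\mu\big(\xi_x\,A_\beta(y)\big),\qquad K_{\alpha\beta}(x,y)=\mu\big(A_\alpha(x)A_\beta(y)\big),$$
$$b_\alpha(x)=\lambda\,\mu\big(\partial^\alpha U'(\vp_x)\big)-\bw(x)\,e_\alpha .$$
Integration by parts in $\vp_x$ gives
$$\mu\Big(\big[(-\Delta+t)\vp_x+\lambda U'(\vp_x)-h_x\big]\,A_\beta(y)\Big)=\eps^{-2}\,1_{x=y}\,e_\beta .$$
Expand $U'$ by \eqref{appell}. The deterministic terms in the bracket disappear, because $A_\beta(y)$ is centered. What remains is
$$(-\Delta_x+t+\bw(x))\,u_\beta(x,y)=\eps^{-2}\,1_{x=y}\,e_\beta-\sum_\alpha b_\alpha(x)K_{\alpha\beta}(x,y).$$
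By Lemma \ref{lemmatrix},
\begin{equation}\label{SD}
|u_\beta(x,y)-\bg_t(x,y)e_\beta|\le\sum_\alpha\int g_t(x,z)\,|b_\alpha(z)|\,|K_{\alpha\beta}(z,y)|\,dz .
\end{equation}
The quantity we shall estimate is
$$\NN(t)=\sup_h\ \max_{\beta,x,y}\ \frac{|u_\beta(x,y)-\bg_t(x,y)e_\beta|}{\omega_t(x-y)} .$$
The next two lemmas bound $b_\alpha$ and $K_{\alpha\beta}$ under the assumption $\NN\le1$. Let $r=q/(q-1)$ be the exponent conjugate to $q$, and note that
\begin{equation}\label{room}
r(p-3)<p-2 .
\end{equation}

\begin{lemma}\label{lemb}
If $\NN(t)\le1$, then for all $h$, $\alpha$ and $x$,
$$\int g_t(x,z)\,|b_\alpha(z)|^r\,dz\le C\lambda^{r-1}.$$
\end{lemma}

\begin{proof}
The power series $R_x(\zeta)=\log\mu(e^{\zeta\cdot\xi_x})-\frac12G_1(0)|\zeta|^2$ has no term of degree less than two. Its gradient in $\zeta$ has the coefficient $u_\beta(x,x)-G_1(0)e_\beta$ in front of $\zeta^\beta$. Use $\NN(t)\le1$, Lemma \ref{lemmatrix} and Lemma \ref{lemgreen}(b). They show that the coefficients of $R_x$ up to degree $p$ are bounded by $CD(x)$, where
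$$D(x)=1+\log t+\delta(x).$$
By Taylor's formula and the definition of $U$, for every multi-index $\gamma$,
\begin{equation}\label{rewick}
\mu\big(\partial^\gamma U(\vp_x)\big)=\big(e^{R_x(\partial)}\,\partial^\gamma P\big)(\psi_x).
\end{equation}
Only derivatives with $|\gamma|\ge2$ occur in $b_\alpha$. For these, the only terms of degree $p-2$ in $\psi_x$ on the right side are the entries of $\Hess P_0(\psi_x)$, and they are cancelled by $\bw$. Hence
$$|b_\alpha|\le C\lambda\,(1+|\psi|)^{p-3}D^p .$$
By \eqref{room} and Young's inequality, there is $k=k(p)\ge2$ such that
$$|b_\alpha|^r\le C\lambda^r\big(|\psi|^{p-2}+D^k\big)\le C\lambda^{r-1}\big(w+t+t\,\delta^k\big).$$
In the last step we used $\lambda\le1\le t$ and $(1+\log t)^k\le Ct$. The Lyapunov bound \eqref{potential} concludes the proof.
\end{proof}

\begin{lemma}\label{lemK}
If $\NN(s)\le1$ for all $s\ge t$, then for all $h$, $\alpha$, $\beta$, $x$ and $y$,
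$$|K_{\alpha\beta}(x,y)|\le C\int_t^\infty\Big(1+\log\frac st\Big)^q\omega_s(x-y)\,\frac{ds}s .$$
\end{lemma}

\begin{proof}
Run the localization process $(\mu_s)_{s\ge t}$ from $\mu$, and put $M_\gamma(s,x)=\mu_s(A_\gamma(x))$. Here $A_\gamma$ is still the Appell polynomial of $\mu$. So $M_0=1$, and for $\gamma\ne0$ the martingale $M_\gamma$ starts from $0$.

Let $A^{(s)}_\gamma$ be the Appell polynomials of $\mu_s$. Formula \eqref{appell} for $\mu_s$ gives $A_\alpha=\sum_{\gamma\le\alpha}M_\gamma A^{(s)}_{\alpha-\gamma}$. The term $\gamma=\alpha$ is constant under $\mu_s$. For the other terms, $\NN(s)\le1$ gives
$$|\Cov_{\mu_s}(A^{(s)}_{\alpha-\gamma}(x),\vp_z)|\le\Theta_s(x-z),$$
whatever the value of the random field $h_s$. Therefore
\begin{equation}\label{covA}
|\Cov_{\mu_s}(A_\alpha(x),\vp_z)|\le\Theta_s(x-z)\,Y_\alpha(s,x),\qquad Y_\alpha=\sum_{\gamma\le\alpha,\ \gamma\ne\alpha}|M_\gamma| .
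\end{equation}
By Lemma \ref{lemgreen}(c), $\int\Theta_s^2\,dx\le C/s$. So \eqref{bracket} yields
$$\E M_\alpha(s,x)^2\le C\int_t^s\E Y_\alpha(\tau,x)^2\,\frac{d\tau}\tau .$$
By induction on $|\alpha|$ we get $\E M_\alpha(s,x)^2\le C(1+\log\frac st)^{|\alpha|}$. In particular $\E Y_\alpha(s,x)^2\le C(1+\log\frac st)^q$.

Finally, $K_{\alpha\beta}(x,y)$ is the expected total bracket of $M_\alpha(\cdot,x)$ and $M_\beta(\cdot,y)$. By \eqref{bracket} and \eqref{covA},
$$|K_{\alpha\beta}(x,y)|\le\int_t^\infty\E\big[Y_\alpha(s,x)Y_\beta(s,y)\big]\,(\Theta_s*\Theta_s)(x-y)\,ds .$$
We conclude by the Cauchy--Schwarz inequality and Lemma \ref{lemgreen}(c).
\end{proof}

\subsection{The continuity argument.}

To start the argument we need a qualitative statement on a fixed lattice.

\begin{lemma}\label{lemcont}
For fixed $\eps$, $L$ and $\lambda$, the function $\NN$ is finite and continuous on $[1,\infty)$, and it tends to $0$ at infinity.
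\end{lemma}

\begin{proof}
By (H), $\Hess U(z)\ge\frac12c_0|z|^{p-2}-B$. Let $\theta\in C_c^\infty(\R^n)$ be equal to $1$ on the unit ball. For large $a$, the function $U(z)+B|z|^2\theta(z/a)$ is convex. So $\mu_{t,h}$ has a density bounded by a constant $B$ with respect to a $t$-uniformly log-concave probability measure. Consequently
\begin{equation}\label{crude}
\mu_{t,h}(\|\xi\|^k)\le B_k\,t^{-k/2}\qquad\text{for all }k\ge1,\ t\ge1\text{ and }h .
\end{equation}

The map $h\mapsto\psi$ is the gradient of a smooth superlinear function with positive definite Hessian, so it is a diffeomorphism of the space of fields. We may thus index the measures by $(t,\psi)$, and take the supremum in $\NN$ over $\psi$.

At fixed $\psi$, the $t$-derivative of the logarithm of the density equals $-\frac12\|\xi\|^2$ plus an affine function of $\xi$. It is orthogonal in $L^2(\mu)$ to all affine functions, because the total mass and the mean are fixed. Its norm is therefore at most that of $\frac12\|\xi\|^2$. By \eqref{crude}, every moment of $\xi$ is bounded and Lipschitz in $t$, uniformly in $\psi$. The same is then true of $u_\beta(x,y)$, which is a polynomial in these moments. It is also true of $\bg_t(x,y)$, since $0\le\bg_t\le1$ and $\partial_t\bg_t=-\bg_t^2$ as operators. As $\omega_t(x)$ is positive and continuous in $t$, the function $\NN$ is finite and continuous.

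By \eqref{crude}, $|K_{\alpha\beta}|\le B/t$. By \eqref{crude} and \eqref{rewick}, $|b_\alpha|\le B(1+|\psi|)^{p-3}$, so that $|b_\alpha|^r\le B(t+w)$. Since $g_t(t+w)=1$ and $g_t1\le1/t$, H\"older's inequality bounds the right side of \eqref{SD} by $Bt^{-1-1/q}$. For $t\ge\eps^{-2}$ we have $\omega_t\ge1/(Bt)$, and hence $\NN(t)\le Bt^{-1/q}$.
\end{proof}

\begin{proof}[Proof of \eqref{maincov}]
Suppose that $t\ge1$ and that $\NN\le1$ on $[t,\infty)$. Let $s\ge t$. By H\"older's inequality, Lemma \ref{lemb} and Lemma \ref{lemgreen}(d),
\begin{align*}
\int g_t(x,z)\,|b_\alpha(z)|\,\omega_s(z-y)\,dz&\le C\lambda^{1/q}\,\big((G_t*\omega_s^q)(x-y)\big)^{1/q}\\
&\le C\Big(\frac\lambda t\Big)^{1/q}\Big(\frac ts\Big)^{1/(2q)}\omega_t(x-y).
\end{align*}
Insert Lemma \ref{lemK} in \eqref{SD} and use this bound. The integral in $s$ converges and does not depend on $t$. We obtain
\begin{equation}\label{boot}
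\NN\le1\text{ on }[t,\infty)\quad\Longrightarrow\quad\NN(t)\le C_*(\lambda/t)^{1/q},
\end{equation}
where $C_*$ depends only on $P$.

Choose $\eta_0\le1$ with $C_*\eta_0^{1/q}\le\frac12$, and put $t_0=\max(1,\lambda/\eta_0)$. By Lemma \ref{lemcont} there is a smallest $t_1\ge t_0$ such that $\NN\le1$ on $[t_1,\infty)$. By \eqref{boot}, $\NN(t_1)\le\frac12$, so continuity forces $t_1=t_0$. Thus $\NN(t)\le C_*(\lambda/t)^{1/q}$ for all $t\ge t_0$.

The vectors $u_\beta(x,y)$ with $|\beta|=1$ are the columns of $\Cov_\mu(\vp_x,\vp_y)$, and $|\bg_t(x,y)|\le G_t(x-y)$. This proves \eqref{maincov} and completes the proof of Theorem \ref{thmmain}.
\end{proof}

\section{\bf The fixed volume case.}\label{secfixed}

When $L$ is fixed, we need neither weak coupling nor the convexity of $P_0$. Call a polynomial \emph{stable} if it is non-constant and its homogeneous part of highest degree is positive outside the origin. We take $\lambda=1$ and $\mu=\mu_{1,0}$, since any coupling, mass or constant external field can be included in $P$. Put
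$$|Df|^2=(\nabla f,G_1\nabla f)\le\|\nabla f\|^2,\qquad\EE(f,f)=\mu(|Df|^2).$$
In this section constants may depend on $L$ and on the polynomials, but not on $\eps$.

\begin{theorem}\label{thmfixed}
If $P$ is stable, there is $C=C(P,L)$ such that, for all $\eps$ and all bounded Lipschitz $f$,
$$\Ent_\mu(f^2)\le C\,\EE(f,f).$$
In particular $\sup_\eps C_{LS}(\mu)<\infty$.
\end{theorem}

\subsection{Nelson's estimate.}

Let $\nu$ be the centered Gaussian measure with covariance $G_1$, and let $V_Q=\int\wick Q(\vp_x)\,dx$. We recall the classical estimate of Nelson \cite{Ne}, with its proof in our setting.

\begin{lemma}\label{lemnelson}
If $Q$ is stable, then $\nu(V_Q^2)+\nu(e^{-V_Q})\le C$.
\end{lemma}

\begin{proof}
Let $d$ be the degree of $Q$. Distinct Wick monomials are orthogonal under $\nu$, and the covariance of $\wick{\vp_x^\alpha}$ and $\wick{\vp_y^\alpha}$ is $\alpha!\,G_1(x-y)^{|\alpha|}$. So the first bound follows from Lemma \ref{lemgreen}(a).

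For $s\ge2$, write $\vp=\vp'+\vp''$ with independent Gaussian fields of covariances $G_1-G_s$ and $G_s$. The conditional expectation $V'$ of $V_Q$ given $\vp'$ is the integral of $Q(\vp'_x)$, Wick ordered with the constant $G_1(0)-G_s(0)\le C\log s$. By stability, $V'\ge-C(\log s)^{d/2}$. By Lemma \ref{lemgreen}(a) again,
$$\|V_Q-V'\|_{L^2}^2\le C\sum_{k=1}^d\int\big(G_1^k-(G_1-G_s)^k\big)dx\le C\sum_{k=1}^d\int G_s\,G_1^{k-1}dx\le Cs^{-1/2},$$
the powers being pointwise. Gaussian hypercontractivity gives $\|V_Q-V'\|_{L^j}\le Cj^{d/2}s^{-1/4}$ for $j\ge2$. Markov's inequality, with $j$ a small multiple of $s^{1/(2d)}$, yields
$$\nu\big(V_Q\le-C(\log s)^{d/2}-1\big)\le C\exp(-c\,s^{1/(2d)}).$$
This tail bound implies the second estimate.
\end{proof}

\subsection{Lyapunov function $e^{V/2}$.}

\begin{proof}[Proof of Theorem \ref{thmfixed}]
We may assume $P(0)=0$. Let $V=V_P$, so that $d\mu=Z^{-1}e^{-V}d\nu$. By Jensen's inequality and Lemma \ref{lemnelson}, $1\le Z\le C$.

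The generator $\LL_0$ of the form $\nu(|Df|^2)$ multiplies the $k$-th Wiener chaos by $-k$. Hence $-\LL_0V=V_{\dot P}$, where $\dot P=\sum_iz_i\partial_iP$, and $\nu(|DV|^2)\le C\nu(V^2)\le C$. The generator of $\EE$ is $\LL=\LL_0-(\nabla V,G_1\nabla\,\cdot\,)$. For $W=e^{V/2}$ we find
$$\frac{-\LL W}W=\frac14|DV|^2+\frac12V_{\dot P}.$$
No divergent constant appears in this identity. By \eqref{lyap},
\begin{equation}\label{lyapV}
\mu(f^2|DV|^2)+2\mu(f^2V_{\dot P})\le4\,\EE(f,f).
\end{equation}

Let $\mu(f^2)=1$. Apply Gross's inequality $\Ent_\nu(g^2)\le2\nu(|Dg|^2)$ to $g=Z^{-1/2}e^{-V/2}f$, and then use \eqref{lyapV}:
\begin{align*}
\Ent_\mu(f^2)&\le\log Z+\mu(f^2V)+4\,\EE(f,f)+\mu(f^2|DV|^2)\\
&\le\log Z+8\,\EE(f,f)-\mu(f^2V_{2\dot P-P}).
\end{align*}
By the entropy inequality and $Z\ge1$,
$$-\mu(f^2V_{2\dot P-P})\le\frac12\Ent_\mu(f^2)+\frac12\log\nu\big(e^{-V_{4\dot P-P}}\big).$$
The polynomial $4\dot P-P$ is stable. Lemma \ref{lemnelson} thus gives the defective inequality
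\begin{equation}\label{DLSI}
\Ent_\mu(f^2)\le16\,\EE(f,f)+C\,\mu(f^2).
\end{equation}

By Rothaus's lemma \cite{BGL}, it remains to prove a Poincar\'e inequality uniformly in $\eps$. Let $f\ge0$ satisfy $\nu(f=0)\ge\frac12$ and $\mu(f^2)=1$. We claim that $\EE(f,f)\ge c>0$, and we may assume $\EE(f,f)\le1$. By \eqref{DLSI} there is a constant $M$ such that $\mu(f^21_{f>M})\le\frac12$. For $v=\min(f,M)$,
$$\tfrac12\le\mu(v^2)\le M\,\nu(e^{-2V})^{1/2}\,\nu(v^2)^{1/2},$$
so $\nu(v^2)\ge c_1>0$.

We now localize to a level set of $V$, with $\theta=\min(1,(2-V/R)_+)$. The function $v\theta$ vanishes on a set of $\nu$-measure at least $\frac12$, so $\nu(v^2\theta^2)\le2\Var_\nu(v\theta)$. The Gaussian Poincar\'e inequality gives
$$c_1\le2\nu(|D(v\theta)|^2)+M^2\nu(V>R)\le4Ze^{2R}\,\EE(f,f)+\frac{M^2}{R^2}\,\nu\big(4|DV|^2+V^2\big).$$
Choose $R$, independent of $\eps$, so that the last term is at most $c_1/2$. The claim follows.

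For a general $f$, let $a$ be a median of $f$ under $\nu$. By homogeneity the claim applies to $(f-a)_+$ and $(f-a)_-$, and therefore
$$\Var_\mu(f)\le\mu((f-a)^2)\le C\,\EE(f,f).$$
\end{proof}

\begin{remark}
The proof of \eqref{DLSI} follows the first method of \cite[Theorem 2.1]{CGWW}, with the free field as reference measure. The substitution $f\mapsto e^{-V/2}f$ goes back to Rosen \cite{Ro}, and the passage to a spectral gap is in the spirit of Aida \cite{Ai}. For the scalar continuum model on a fixed torus, a spectral gap for the stochastic quantization dynamics was obtained by Tsatsoulis and Weber \cite{TW}. Theorem \ref{thmfixed} gives the LSI, and it does so with the smaller Cameron--Martin gradient $|Df|$. Its constant depends on $L$, as it must at strong coupling. \hfill$\diamondsuit$
\end{remark}

\end{document}
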